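\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\om}{\Omega}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\va}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\lda}{\lambda}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\wc}{\rightharpoonup}
\newcommand{\f}{\frac}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
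\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title[Energy quantization for supercritical equations]{Energy quantization for supercritical Lane--Emden and Fujita equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the loss of compactness for the supercritical Lane--Emden equation
$$
-\Delta_qu=|u|^{p-1}u\quad\text{in }\om\subset\R^n,\quad p+1=\f{mq}{m-q},\quad 1<q<m<n,
$$
and, when $q=2$, for its gradient flow, the Fujita equation. Consider a bounded Palais--Smale sequence whose inner variations are bounded as measures. If $m$ is not an integer, we show that a subsequence converges strongly in the interior. If $m$ is an integer, we show that the defect measure is $(n-m)$-rectifiable, and that its density is almost everywhere a finite sum
$$
\Theta=\sum_{j=1}^J\int_{\R^m}|\na W_j|^q,
$$
where the $W_j$ are entire solutions of the critical equation in $\R^m$. We deduce the same identity for suitable weak solutions of the Fujita equation, which solves the energy quantization problem posed by K. Wang and J. Wei. In particular, nonnegative solutions concentrate on an integral Brakke flow of codimension $m$ wherever their weak limit is locally bounded. The proofs use no monotonicity formula for the solutions, and they also extend Pacard's partial regularity theorem to every $q\in(1,n)$.
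\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Problem setting and main results} This paper concerns the concentration of energy for the Lane--Emden equation
\begin{equation}
-\Delta_qu:=-\dv(|\na u|^{q-2}\na u)=|u|^{p-1}u\quad\text{in }\om,\label{LE}
\end{equation}
and, when $q=2$, for the Fujita equation
\begin{equation}
\pa_tu-\Delta u=|u|^{p-1}u\quad\text{in }\om\times(0,1).\label{Fuj}
\end{equation}
Here $\om\subset\R^n$ is a bounded domain, $1<q<n$, and $p+1>\f{nq}{n-q}$. We define real numbers $m\in(q,n)$, $k$, and $\beta$ by
$$
\f1m=\f1q-\f1{p+1},\quad k=n-m,\quad\beta=\f{m}{p+1}=\f mq-1.
$$
Thus $p+1$ is the Sobolev exponent of $W^{1,q}$ in dimension $m$. We work in the space $X(\om):=(W^{1,q}\cap L^{p+1})(\om)$. With $R(\xi):=|\xi|^{q-2}\xi\otimes\xi$, the energy density and the stress tensor of $u\in X(\om)$ are
$$
e(u):=\f{|\na u|^q}{q}-\f{|u|^{p+1}}{p+1},\quad T[u]:=e(u)I-R(\na u).
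$$
To treat the two equations together, we allow errors in both the outer and the inner variation of the energy. Let $q'=\f q{q-1}$ and $s=\f{p+1}p$.

\begin{defn}[Approximate and stationary solutions]
A function $u\in X(\om)$ is an approximate solution of \eqref{LE}, with data $(F,g)\in L^{q'}(\om,\R^n)\times L^s(\om)$, if the following conditions hold.
\begin{enumerate}[label=$(\arabic*)$]
\item For any $\vp\in C_0^\infty(\om)$,
\begin{equation}
\int_\om|\na u|^{q-2}\na u\cdot\na\vp=\int_\om\big((|u|^{p-1}u+g)\vp+F\cdot\na\vp\big).\label{Weak}
\end{equation}
\item The distribution $\dv T[u]$ is a finite vector-valued measure. Its total variation is denoted by $\sigma_u$.
\end{enumerate}
If $F=0$, $g=0$, and $\sigma_u=0$, we call $u$ a stationary solution.
\end{defn}

\begin{defn}[Admissible sequences]
A sequence $\{u_i\}$ of approximate solutions is admissible if it is bounded in $X(\om)$, its data $(F_i,g_i)$ converge strongly in $L^{q'}\times L^s$, and $\sup_i\sigma_{u_i}(\om)<+\infty$.
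\end{defn}

Bounded sequences of stationary solutions are admissible. So are bounded Palais--Smale sequences, for which $(F_i,g_i)\to0$, provided that their inner variations stay bounded as measures.

\begin{defn}[Bubbles]
Let $m$ be an integer. A bubble is a nonzero weak solution $W\in\dot W^{1,q}(\R^m)$ of $-\Delta_qW=|W|^{p-1}W$ in $\R^m$. Its energy is
$$
\cE(W):=\int_{\R^m}|\na W|^q=\int_{\R^m}|W|^{p+1}.
$$
\end{defn}

Let $S_{m,q}$ be the best constant in the inequality $S_{m,q}\|v\|_{p+1}^q\leq\|\na v\|_q^q$ on $\R^m$. Every bubble satisfies $\cE(W)\geq\Lambda:=S_{m,q}^{m/q}$. Nonnegative bubbles are the Aubin--Talenti extremals \cite{CGS89,Vet16,Sci16,CFR20}, so their energy equals $\Lambda$. If $W$ is a bubble and $(x,y)\in\R^m\times\R^k$, then $\lda^{-\beta}W(x/\lda)$ solves \eqref{LE} in $\R^n$. As $\lda\to0^+$, its energy concentrates on a $k$-plane with density $\cE(W)$. For a construction of solutions concentrating along curves, see \cite{DMP10}.

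In the critical case $m=n$, Struwe's global compactness theorem \cite{Str84} says that the energy lost by a Palais--Smale sequence is a finite sum of bubble energies; see \cite{MW10} for $q\neq2$. In the supercritical case, the existing theory is for $q=2$ and rests on the monotonicity formula and the partial regularity theorem of Pacard \cite{Pac93,Pac94}. For sequences of stationary solutions, Wang and Wei \cite{WW15} proved that no energy is lost if $m\notin\Z$. If $m\in\Z$, they proved that the defect measure is $k$-rectifiable, bounded its density from above and below, and extracted a bubble. In \cite[Part I]{WW21}, they developed the corresponding theory for \eqref{Fuj} and identified the limit as a generalized Brakke flow. They proved the quantization of the defect measure when $m=n$, and listed the general case as an open problem in \cite[\S2]{WW21}. To our knowledge, the density has not been determined for $m<n$, even in the elliptic case.

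The corresponding energy identity holds for harmonic maps, by Lin and Rivi\`ere \cite{LR02} for spheres and by Naber and Valtorta \cite{NV24} for general targets. It also holds for Yang--Mills connections \cite{NV19}. On the other hand, quantization fails for the Ginzburg--Landau equation in dimensions at least three \cite{PS23}.

Our first theorem is a supercritical counterpart of Struwe's theorem.

\begin{thm}\label{main}
Let $\{u_i\}$ be an admissible sequence. Up to a subsequence, $u_i\wc u$ weakly in $X(\om)$, and there is a nonnegative Radon measure $\nu$ on $\om$ such that
$$
|\na u_i|^q\ud z\wc^*|\na u|^q\ud z+\nu,\quad|u_i|^{p+1}\ud z\wc^*|u|^{p+1}\ud z+\nu.
$$
Moreover, we have the following.
\begin{enumerate}[label=$(\arabic*)$]
\item If $m\notin\Z$, then $\nu=0$ and $u_i\to u$ strongly in $X(\om')$ for any $\om'\subset\subset\om$.
\item If $m\in\Z$, then $\nu=\Theta\HH^k\llcorner\Sigma$ for a countably $k$-rectifiable set $\Sigma$, and
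\begin{equation}
T[u_i]\ud z\wc^*T[u]\ud z+\f1m\Pi\nu,\label{Tlimit}
\end{equation}
where $\Pi(z)$ is the orthogonal projection onto the approximate tangent space $T_z\Sigma$. For $\HH^k$-a.e. $z\in\Sigma$, there are finitely many bubbles $W_1,\dots,W_J$ such that
\begin{equation}
\Theta(z)=\sum_{j=1}^J\cE(W_j).\label{identity}
\end{equation}
Each $W_j$, regarded as a function on $\R^n$ invariant along $T_z\Sigma$, is a local weak limit of functions $\lda_l^\beta u_{i_l}(z_l+\lda_l\cdot)$ with $i_l\to+\infty$, $z_l\to z$, and $\lda_l\to0^+$.
\item If $m\in\Z$ and $u_i\geq0$, then $\Theta\in\Lambda\Z_+$ holds $\HH^k$-a.e. on $\Sigma$.
\end{enumerate}
\end{thm}

We turn to \eqref{Fuj}, for which $q=2$ and $m=\f{2(p+1)}{p-1}$. We use the class of solutions considered in \cite{WW21}. It contains the smooth solutions.

\begin{defn}[Suitable weak solutions]
Let $u\in L^{p+1}(\om\times(0,1))$ with $\na u,\pa_tu\in L^2(\om\times(0,1))$. We call $u$ a suitable weak solution if \eqref{Fuj} and
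\begin{equation}
\dv T[u]=-\pa_tu\na u\label{ParSta}
\end{equation}
hold in the sense of distributions, and for any nonnegative $\vp\in C_0^\infty(\om\times(0,1))$,
\begin{equation}
\iint\big(e(u)\pa_t\vp-|\pa_tu|^2\vp-\pa_tu\na u\cdot\na\vp\big)\geq0.\label{LEI}
\end{equation}
\end{defn}

The next theorem solves the quantization problem of \cite{WW21}.

\begin{thm}\label{flow}
Let $p=\f{m+2}{m-2}$ with $m\in\{3,\dots,n-1\}$. Assume that $\{u_i\}$ are suitable weak solutions of \eqref{Fuj} with
$$
\sup_i\int_0^1\int_\om\big(|\na u_i|^2+|u_i|^{p+1}+|\pa_tu_i|^2\big)<+\infty.
$$
Up to a subsequence, $u_i\wc u$ weakly, and there are Radon measures $\nu_t$ on $\om$ such that
\begin{align*}
|\na u_i|^2\ud z\ud t&\wc^*|\na u|^2\ud z\ud t+\nu_t\ud t,\\
|u_i|^{p+1}\ud z\ud t&\wc^*|u|^{p+1}\ud z\ud t+\nu_t\ud t.
\end{align*}
Moreover, we have the following.
\begin{enumerate}[label=$(\arabic*)$]
\item For a.e. $t$, $\nu_t=\Theta_t\HH^k\llcorner\Sigma_t$, where $\Sigma_t$ is countably $k$-rectifiable and $\Theta_t$ is $\HH^k$-a.e. a finite sum of energies of bubbles. These bubbles are blow-up limits of $\{u_i(\cdot,t)\}$, as in Theorem \ref{main}.
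\item If $u_i\geq0$, then $\Lambda^{-1}\nu_t$ is the weight of an integral $k$-varifold for a.e. $t$.
\item Let $U$ be an open space-time cylinder in which $u$ is locally bounded. In $U$, for a.e. $t$, the varifold associated with $\nu_t$ has a generalized mean curvature $\bH(\cdot,t)$. We have $\bH\in L^2(\nu_t\ud t)$, and Brakke's inequality
\begin{equation}
\iint\big(\pa_t\vp+\na\vp\cdot\bH-\vp|\bH|^2\big)\ud\nu_t\ud t\geq0\label{Brakke}
\end{equation}
holds for any nonnegative $\vp\in C_0^\infty(U)$. In particular, if $u_i\geq0$, then $\{\Lambda^{-1}\nu_t\}$ is an integral Brakke flow in $U$.
\end{enumerate}
\end{thm}

The new assertions here are the energy identity and the integrality. The inequality \eqref{Brakke} is a form of the generalized Brakke flow of \cite{WW21}, and we include its short proof for completeness.

Our method also gives partial regularity. For $q=2$, the following result goes back to Pacard \cite{Pac93}.

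\begin{thm}\label{partial}
There exist $\va_0>0$ and $\alpha\in(0,1)$, depending only on $n,p$, and $q$, with the following property. If $u$ is a stationary solution of \eqref{LE}, $B_r(z)\subset\om$, and
$$
r^{m-n}\int_{B_r(z)}\big(|\na u|^q+|u|^{p+1}\big)\leq\va_0,
$$
then $u\in C^{1,\alpha}_{\mathrm{loc}}(B_{r/2}(z))$. Consequently, every stationary solution is $C^{1,\alpha}_{\mathrm{loc}}$ outside a relatively closed set of zero $\HH^{n-m}$ measure.
\end{thm}

\subsection{Difficulties and approaches} We keep track of the weak limit and the defect measure simultaneously. When the weak limit is negligible, the defect of the stress tensor is a stationary measure of index $m$ in the sense of Moser \cite{Mos03}. For $q=2$, this identification appears in \cite[\S1.1]{FWZ24}. After a blow-up, it reduces the energy identity to the case in which the energy concentrates on a $k$-plane. As in \cite{Lin99,LR02}, we then study the $m$-dimensional slices orthogonal to the plane. Three difficulties remain.

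The first is the energy of the necks between bubbles. We avoid estimating it by measuring the defect with $|u|^{p+1}$. On a slice of bounded energy, the profile decomposition of Solimini \cite{Sol95} and G\'erard \cite{Ger98} accounts for all of this quantity, and it remains to check that the profiles solve the equation. For $m=n$, this route to global compactness was taken in \cite{PP15}.

The second is that a definite part of the energy might be carried by a small set of slices with very large energy. For a nonnegative energy density, this is excluded by Allard's strong constancy lemma \cite{All86}. Since $e(u)$ changes sign, that argument gives only convergence in measure, and it does not control the two terms of $e(u)$ separately. We overcome this by a Lipschitz truncation in the tangential variables alone, modeled on \cite{AF84,FMP98}. Testing the equation with the truncation error shows that the two terms are equally distributed on the exceptional slices. This restores the positivity of the energy there.

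The third is the lower bound on the density of $\nu$. We know of no monotonicity formula for \eqref{LE} when $q\neq2$. Even for $q=2$, the errors caused by the data need not be summable over scales. We therefore reverse the usual order of the proof. The analysis on a plane is carried out first, and it excludes concentration on a plane with small density. By compactness, a sum of Wolff type then decays geometrically from one scale to the next, and a stopping time argument gives a clearing-out estimate. Blow-up arguments were used to control Wolff energies, in the setting of Riesz transforms, in \cite{JNRT20}.

\subsection{Further discussions and remarks} The bound on the inner variations cannot be dropped from Theorem \ref{main}. Let $q=2$, $m\in\Z$, and let $W$ be a positive bubble. Take smooth functions $\chi_i:\R^k\to[0,1]$ that converge weakly to $\f12$ and equal $0$ or $1$ outside sets whose measures tend to zero. If $\lda_i\to0^+$ fast enough, then $\lda_i^{-\beta}W(x/\lda_i)\chi_i(y)$ is a bounded Palais--Smale sequence in $B_1$, and its defect measure has density $\f\Lambda2$.

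Suppose that the $u_i$ are nonnegative stationary solutions. By \eqref{Tlimit}, $\Lambda^{-1}\nu$ is a stationary integral varifold in any open set where $u$ is stationary, for instance in $\om$ if $u=0$. The regularity theory of such varifolds then applies; see \cite{All72} and the recent preprint \cite{Ope26}. Similarly, if $u_i\geq0$ and $\Theta_t<2\Lambda$ in Theorem \ref{flow}, then the flow in $U$ has unit density, which is the hypothesis of the partial regularity theorems in \cite{Bra78,KT14}. Wang and Wei also ask for a Brakke-type regularity theorem for the limit. We do not prove such a theorem across the singular set of $u$.

\subsection{Organization of the paper} In \S\ref{Prelim}, we collect the properties of defect measures and the results that we quote. In \S\ref{Plane}, we prove the energy identity for sequences concentrating on a plane. We use it in \S\ref{Clearing} to establish the clearing-out estimate. The three theorems are proved in \S\ref{Proofs}.

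\subsection{Notations and conventions}
\begin{itemize}
\item The letter $C$ denotes positive constants that are independent of the index $i$. In \S\ref{Clearing}, they depend only on $n,p$, and $q$.
\item $B_r^d$ is the open ball of radius $r$ centered at the origin of $\R^d$, and $|S|$ is the Lebesgue measure of $S$. The symbol $\wc^*$ means convergence against continuous functions with compact support.
\item $Q_0:=[-\f12,\f12)^n$. For a cube $Q$ with side $\ell(Q)$, $tQ$ is the open concentric cube with side $t\ell(Q)$.
\item $M$ is the uncentered Hardy--Littlewood maximal operator over balls. Functions are extended by zero before $M$ is applied.
\item For an approximate solution $u$ with data $(F,g)$, we set
$$
\mu_u:=(|\na u|^q+|u|^{p+1})\ud z,\quad\omega_u:=(|F|^{q'}+|g|^s)\ud z.
$$
For a sequence $\{u_i\}$, we write $\mu_i,\omega_i,\sigma_i$.
\item For a Radon measure $\nu$, we set $\Sigma^*(\nu):=\{z:\limsup_{r\to0^+}r^{-k}\nu(B_r(z))>0\}$.
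\end{itemize}

\section{Preliminaries}\label{Prelim}

\subsection{Scaling and defect measures} If $u$ is an approximate solution, then so is $u^{z,r}:=r^\beta u(z+r\cdot)$, with data $r^{m/q'}F(z+r\cdot)$ and $r^{m/s}g(z+r\cdot)$. We have
\begin{equation}
\begin{gathered}
\mu_{u^{z,r}}=r^{-k}\mu_u(z+r\cdot),\quad\omega_{u^{z,r}}=r^{-k}\omega_u(z+r\cdot),\\
\sigma_{u^{z,r}}=r^{1-k}\sigma_u(z+r\cdot).
\end{gathered}\label{scale}
\end{equation}
By mollification, \eqref{Weak} holds for any $\vp\in X(\om)$ with compact support.

\begin{lem}[\cite{BM92}, Theorem 2.1]\label{BM}
Assume that $v_i\wc v$ in $W^{1,q}(\om)$ and $-\Delta_qv_i=h_i-\dv F_i$, where $\{h_i\}$ is bounded in $L^1$ and $\{F_i\}$ converges strongly in $L^{q'}$. Then, up to a subsequence, $\na v_i\to\na v$ a.e. in $\om$.
\end{lem}

By a defect pair $(\nu,A)$, we mean a finite nonnegative Radon measure $\nu$ and a Borel field $A$ of nonnegative symmetric matrices with trace one.

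\begin{lem}\label{defect}
Assume that $u_i\wc u$ in $X(\om)$, and that $u_i$ satisfies \eqref{Weak} with data $(F_i,g_i)$ converging strongly to $(F,g)$. Then $u$ satisfies \eqref{Weak} with data $(F,g)$. Up to a subsequence, there is a defect pair $(\nu,A)$ such that
$$
R(\na u_i)\ud z\wc^*R(\na u)\ud z+A\nu,\quad|u_i|^{p+1}\ud z\wc^*|u|^{p+1}\ud z+\nu.
$$
In particular, $T[u_i]\ud z\wc^*T[u]\ud z+\f1m(I-mA)\nu$.
\end{lem}

\begin{proof}
By Lemma \ref{BM}, we may assume that $u_i$ and $\na u_i$ converge a.e. Hence $|\na u_i|^{q-2}\na u_i$ and $|u_i|^{p-1}u_i$ converge weakly, in $L^{q'}$ and $L^s$, to the corresponding expressions in $u$. This gives the equation for $u$. By Fatou's lemma, the defect of $R(\na u_i)$ is a measure with values in the nonnegative symmetric matrices, and we write it as $A\nu$. Let $\nu'$ be the defect of $|u_i|^{p+1}$. For $\vp\in C_0^\infty(\om)$, test the equation of $u_i$ with $\vp u_i$ and that of $u$ with $\vp u$. Apart from $\int\vp|\na u_i|^q$ and $\int\vp|u_i|^{p+1}$, each term pairs a strongly convergent sequence with a weakly convergent one. It follows that $\int\vp\ud\nu=\int\vp\ud\nu'$.
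\end{proof}

\subsection{Sequences with vanishing energy} We need a similar description when the energy tends to zero.

\begin{defn}[Vanishing sequences]
A vanishing sequence consists of approximate solutions $u_i$ in $3Q_0$ and positive numbers $a_i\to0$ such that
$$
\mu_i(3Q_0)\leq a_i,\quad(\omega_i+\sigma_i)(3Q_0)=o(a_i).
$$
\end{defn}

\begin{lem}\label{vanish}
Let $\{(u_i,a_i)\}$ be a vanishing sequence. Up to a subsequence, there are $v\in W^{1,q}(3Q_0)$, $c\in\R$, and a defect pair $(\nu,A)$ such that the following properties hold.
\begin{enumerate}[label=$(\arabic*)$]
\item $a_i^{-1/(p+1)}u_i\to c$ a.e., and
$$
a_i^{-1}R(\na u_i)\ud z\wc^*R(\na v)\ud z+A\nu,\quad a_i^{-1}|u_i|^{p+1}\ud z\wc^*|c|^{p+1}\ud z+\nu.
$$
\item $|\na v|^q+|c|^{p+1}\leq C_0$ in $\f52Q_0$, where $C_0$ depends only on $n$ and $q$.
\item $\dv((I-mA)\nu)=0$, and $r^{-k}\nu(\ol B_r(z))$ is nondecreasing in $r$ as long as $\ol B_r(z)\subset3Q_0$.
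\end{enumerate}
\end{lem}

\begin{proof}
Let $w_i=a_i^{-1/(p+1)}u_i$, let $c_i$ be its average over $3Q_0$, and set $v_i=a_i^{-1/m}(w_i-c_i)$. Then $\na v_i=a_i^{-1/q}\na u_i$, so that $\|\na v_i\|_q\leq1$ and $\|w_i\|_{p+1}\leq1$. By Poincar\'e's inequality, we may assume that $v_i\wc v$ in $W^{1,q}$, $c_i\to c\in[-1,1]$, and $w_i\to c$ a.e. The equation becomes
\begin{equation}
-\Delta_qv_i=a_i^{1/m}\big(|w_i|^{p-1}w_i+\wt g_i\big)-\dv\wt F_i,\label{normal}
\end{equation}
where $\wt F_i=a_i^{-1/q'}F_i\to0$ in $L^{q'}$ and $\wt g_i=a_i^{-1/s}g_i\to0$ in $L^s$. By Lemma \ref{BM}, we may assume that $\na v_i\to\na v$ a.e., and so $\Delta_qv=0$. The second property follows from the interior gradient estimate for $q$-harmonic functions \cite{DiB83,Tol84}.

Let $A\nu$ and $\nu'$ be the defects of $R(\na v_i)$ and $|w_i|^{p+1}$. Test \eqref{normal} with $\vp v_i$. The left hand side converges to
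$$
\int\vp\ud\nu+\int|\na v|^{q-2}\na v\cdot\na(\vp v)=\int\vp\ud\nu.
$$
The right hand side equals $\int\vp|w_i|^{p-1}w_i(w_i-c_i)+o(1)$, which converges to $\int\vp\ud\nu'$. Thus $\nu=\nu'$, and the first property holds.

Since $v$ minimizes $\int|\na v|^q$ under compactly supported perturbations, the tensor $\f1q|\na v|^qI-R(\na v)$ is divergence free. The limit of $a_i^{-1}T[u_i]$ is also divergence free, because $\sigma_i(3Q_0)=o(a_i)$. Subtracting, we obtain $\dv((I-mA)\nu)=0$. To prove the monotonicity, translate the center to the origin and test this identity with $\phi(|z|/r)z$, where $\phi$ is a nonincreasing cutoff that is constant near $0$. This gives
$$
\f{\mathrm d}{\mathrm dr}\left(r^{-k}\int\phi\Big(\f{|z|}r\Big)\ud\nu\right)=-mr^{-k-2}\int\phi'\Big(\f{|z|}r\Big)\f{Az\cdot z}{|z|}\ud\nu\geq0.
$$
We conclude by letting $\phi$ decrease to the indicator function of $[0,1]$.
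\end{proof}

\subsection{Rectifiability} We use the following standard facts on densities; see \cite{Mat95}. For a Radon measure $\nu$, the set $\Sigma^*(\nu)$ has $\sigma$-finite $\HH^k$ measure, and $\nu(B_r(z))=O(r^k)$ for $\HH^k$-a.e. $z$. If $\nu(E)=0$, then $\nu(B_r(z))=o(r^k)$ for $\HH^k$-a.e. $z\in E$. If $f\in L^1$, then $\int_{B_r(z)}|f|=o(r^k)$ for $\HH^k$-a.e. $z$.

Let $\cI^\ell$ be the $\ell$-dimensional integral-geometric measure. It vanishes on $\HH^\ell$-null sets. By the Besicovitch--Federer theorem, it also vanishes on purely $\ell$-unrectifiable sets of $\sigma$-finite $\HH^\ell$ measure. The next statement is \cite[Theorem 1.3]{ADHR19} for the operator $(T,b)\mapsto\dv T-b$.

\begin{lem}[\cite{ADHR19}]\label{ADHR}
Let $T$ be a matrix-valued Radon measure such that $\dv T$ is a Radon measure, and let $\ell\in\{1,\dots,n\}$. If $E$ is a Borel set with $\cI^\ell(E)=0$, then $\f{\mathrm dT}{\mathrm d|T|}$ has rank less than $\ell$ at $|T|$-a.e. point of $E$.
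\end{lem}

We deduce a variant of the rectifiability theorem in \cite{Mos03}.

\begin{lem}\label{rect}
Let $(\nu,A)$ be a defect pair and $T_0\in L^1(\om,\R^{n\times n})$. Assume that the divergence of $T=T_0\ud z+(I-mA)\nu$ is a Radon measure. If $m\notin\Z$, then $\nu(\Sigma^*(\nu))=0$. If $m\in\Z$, then $\nu\llcorner\Sigma^*(\nu)=\Theta\HH^k\llcorner\Sigma$, where $\Sigma$ is countably $k$-rectifiable and $0<\Theta<+\infty$. In this case, for $\HH^k$-a.e. $z\in\Sigma$, we have $A(z)=\f1m(I-\Pi(z))$ and, as $r\to0^+$,
\begin{equation}
r^{-k}\nu(z+r\cdot)\wc^*\Theta(z)\HH^k\llcorner T_z\Sigma,\quad\int_{B_r(z)}|A-A(z)|\ud\nu=o(r^k).\label{tangent}
\end{equation}
\end{lem}

\begin{proof}
Since $A\geq0$ has trace one, the eigenvalue $\f1m$ has multiplicity at most $\lfloor m\rfloor$. Thus $I-mA$ has rank at least $\ell:=\lceil k\rceil$. The set $\Sigma^*(\nu)$ is Lebesgue null, so Lemma \ref{ADHR} shows that $\nu$ vanishes on all its $\cI^\ell$-null Borel subsets. If $k<\ell$, then $\Sigma^*(\nu)$ itself is such a subset. If $k=\ell$, it follows that $\nu\llcorner\Sigma^*(\nu)$ is absolutely continuous with respect to $\HH^k$, and that it gives no mass to the purely unrectifiable part of $\Sigma^*(\nu)$. This gives $\Theta$ and $\Sigma$, and \eqref{tangent} follows from the existence of approximate tangent spaces and of Lebesgue points.

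At $\HH^k$-a.e. $z\in\Sigma$, we also have $\int_{B_r(z)}|T_0|=o(r^k)$ and $|\dv T|(B_r(z))=O(r^k)$. Blowing up at $z$, we see that $(I-mA(z))\HH^k\llcorner T_z\Sigma$ is divergence free. Hence $A(z)\xi=\f1m\xi$ for any $\xi\perp T_z\Sigma$. These $m$ directions exhaust the trace, so $A(z)$ vanishes on $T_z\Sigma$.
\end{proof}

\subsection{A constancy lemma and the profile decomposition} In this subsection, $m$ and $k$ are integers. The following lemma is the part of Allard's strong constancy lemma \cite{All86} that needs no sign condition.

\begin{lem}\label{constancy}
Let $D\subset\R^k$ be a ball, and let $\{h_i\}$ be bounded in $L^1(D)$ with $h_i\ud y\wc^*0$. Assume that $\na h_i=\dv Y_i+b_i$, where the matrix fields $Y_i$ and the measures $b_i$ satisfy $\|Y_i\|_{L^1(D)}+|b_i|(D)\to0$. Then $h_i\to0$ in measure.
\end{lem}

\begin{proof}
For $\zeta\in C_0^\infty(D)$, we have $\na(\zeta h_i)=\dv(\zeta Y_i)+\wt b_i$, where the measures $\wt b_i=\zeta b_i-Y_i\na\zeta+h_i\na\zeta$ are bounded and tend to zero weakly. We mollify this identity at scales tending to zero so fast that $\zeta h_i$ changes by $o(1)$ in $L^1$. Thus we may assume that all three terms are smooth. If $\Gamma$ is the fundamental solution of $\Delta$ in $\R^k$, then
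$$
\zeta h_i=\sum_{j,l}\pa_j\pa_l\Gamma*(\zeta Y_i^{jl})+\sum_j\pa_j\Gamma*\wt b_i^j.
$$
The first sum tends to zero in measure by the weak $(1,1)$ Calder\'on--Zygmund inequality. Since $\na\Gamma\in L^1_{\mathrm{loc}}$, the second sum is precompact in $L^1_{\mathrm{loc}}$, and it tends to zero in the sense of distributions. Hence $\zeta h_i\to0$ in measure.
\end{proof}

We use the profile decomposition in the following form. The last identity in it follows from the mutual divergence of the rescalings and the vanishing of the remainder in $L^{p+1}$; see also \cite{Ger98,Oku21}.

\begin{lem}[\cite{Sol95}, Theorem 2]\label{profile}
Let $\{v_i\}$ be bounded in $\dot W^{1,q}(\R^m)$. Up to a subsequence, there is an at most countable, possibly empty, family of nonzero $W_j\in\dot W^{1,q}(\R^m)$, with points $x_i^j$ and scales $\lda_i^j>0$, such that $(\lda_i^j)^\beta v_i(x_i^j+\lda_i^j\cdot)\wc W_j$ for any $j$, and
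$$
\sum_j\|\na W_j\|_q^q\leq\liminf_{i\to+\infty}\|\na v_i\|_q^q,\quad\sum_j\|W_j\|_{p+1}^{p+1}=\lim_{i\to+\infty}\|v_i\|_{p+1}^{p+1}.
$$
\end{lem}

\section{Concentration on a plane}\label{Plane}

Until the last subsection, we assume that $m$ is an integer. We write $z=(x,y)\in\R^m\times\R^k$, and set $V=\{0\}^m\times\R^k$ and $\cC=B_2^m\times B_5^k$. The main result of this section is the following.

\begin{prop}\label{flat}
Let $\{u_i\}$ be approximate solutions in $\cC$, and let $a_i>0$ with $a_i\to a\in[0,+\infty)$. Assume that
\begin{gather}
a_i^{-1}|\na u_i|^q\ud z\wc^*\HH^k\llcorner V,\quad a_i^{-1}|u_i|^{p+1}\ud z\wc^*\HH^k\llcorner V\quad\text{in }\cC,\label{flat1}\\
\int_\cC|\na_yu_i|^q+(\omega_i+\sigma_i)(\cC)=o(a_i).\label{flat2}
\end{gather}
Then $a>0$, and $a=\sum_{j=1}^J\cE(W_j)$ for finitely many bubbles. Along a subsequence, each function $(x,y)\mapsto W_j(x)$ is a local weak limit of $u_i^{z_i,\lda_i}$, for some $z_i\in\cC$ and $\lda_i\to0^+$.
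\end{prop}

\subsection{Energies of slices} Let $D=B_4^k$. By \eqref{flat1} and a diagonal argument, there are $\delta_i\in(0,\f12)$ with $\delta_i\to0$ and $\mu_i((B_1^m\setminus B_{\delta_i}^m)\times D)=o(a_i)$. For $y\in D$, define
\begin{gather*}
G_i(y):=\f1{a_i}\int_{B_1^m}|\na u_i|^q\ud x,\quad P_i(y):=\f1{a_i}\int_{B_1^m}|u_i|^{p+1}\ud x,\quad Z_i:=G_i+P_i,\\
\begin{aligned}
\tau_i(y):={}&\f1{a_i}\int_{B_1^m}\big(|\na_yu_i|^q+|F_i|^{q'}+|g_i|^s\big)\ud x\\
&+\f1{a_i}\int_{B_1^m\setminus B_{\delta_i}^m}\big(|\na u_i|^q+|u_i|^{p+1}\big)\ud x.
\end{aligned}
\end{gather*}
The assumptions give
\begin{equation}
\|Z_i\|_{L^1(D)}\leq C,\quad\|\tau_i\|_{L^1(D)}\to0,\quad G_i\ud y\wc^*\mathrm dy,\quad P_i\ud y\wc^*\mathrm dy.\label{slices}
\end{equation}
We also set
\begin{equation}
E_i:=\f{G_i}q-\f{P_i}{p+1}=\f{P_i}m+\f{G_i-P_i}q.\label{Ei}
\end{equation}
Fix $\chi\in C_0^\infty(B_1^m)$ with $0\leq\chi\leq1$ and $\chi=1$ on $B_{1/2}^m$.

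\begin{lem}\label{Econst}
$E_i\to\f1m$ in measure on $D$.
\end{lem}

\begin{proof}
Let $\wt E_i(y)=a_i^{-1}\int\chi e(u_i)\ud x$, so that $|\wt E_i-E_i|\leq\tau_i$. Multiply the $y$-components of $a_i^{-1}\dv T[u_i]$ by $\chi(x)$ and integrate in $x$. We obtain $\na\wt E_i=\dv Y_i+b_i$, where
$$
Y_i=\f1{a_i}\int\chi|\na u_i|^{q-2}\na_yu_i\otimes\na_yu_i\ud x,
$$
and
$$
\|Y_i\|_{L^1(D)}+|b_i|(D)\leq\f C{a_i}\left(\int_{B_1^m\times D}|\na u_i|^{q-1}|\na_yu_i|+\sigma_i(\cC)\right).
$$
The right hand side tends to zero by H\"older's inequality and \eqref{flat2}. We apply Lemma \ref{constancy} to $\wt E_i-\f1m$.
\end{proof}

\subsection{Equi-integrability} The next lemma shows that small sets of slices carry little energy.

\begin{lem}\label{equi}
The sequence $\{Z_i\}$ is equi-integrable on $B_1^k$.
\end{lem}

\begin{proof}
Fix a large integer $L$. The constants below do not depend on $L$.

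\smallskip
\emph{Step 1. The exceptional set.} Since $q>1$, the maximal theorem gives
$$
\sum_{j\in\Z}2^j|\{M(Z_i^{1/q})>2^{j/q}\}|\leq C\|M(Z_i^{1/q})\|_q^q\leq C.
$$
Hence there is $K_i\in\{2^{L+1},\dots,2^{2L}\}$ such that the open set $S_i:=\{M(Z_i^{1/q})>K_i^{1/q}\}$ satisfies
\begin{equation}
K_i|S_i|\leq CL^{-1}.\label{pigeon}
\end{equation}
Outside $S_i$, we have $Z_i\leq4^L$ a.e.

\smallskip
\emph{Step 2. Truncation in the variable $y$.} In this step, we write $u=u_i$. Take a Whitney decomposition $\{Q\}$ of $S_i$ and a partition of unity $\{\phi_Q\}$ as in \cite[Chapter VI]{Ste70}. Thus $\phi_Q$ is supported in $Q^*=\f98Q\subset S_i$, $|\na\phi_Q|\leq C\ell(Q)^{-1}$, and the cubes $Q^*$ have bounded overlap. Let $B_Q$ be the concentric ball of radius $C(k)\ell(Q)$, with $C(k)$ so large that $B_Q$ meets $\R^k\setminus S_i$ and contains every $(Q')^*$ that meets $Q^*$. We keep only those cubes for which $Q^*$ meets $B_2^k$. By \eqref{pigeon}, they satisfy $B_Q\subset D$ if $L$ is large. Define
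$$
u_Q(x):=\f1{|Q^*|}\int_{Q^*}u(x,y)\ud y,\quad\wt u:=\sum_Q\phi_Qu_Q,\quad\psi:=\sum_Q\phi_Q(u-u_Q).
$$
Poincar\'e's inequality in $y$ gives
$$
\|u-u_Q\|_{L^q(B_1^m\times Q^*)}\leq C\ell(Q)\|\na_yu\|_{L^q(B_1^m\times Q^*)}.
$$
Therefore the series for $\psi$ converges in $X(B_1^m\times D)$ and, with norms taken on $B_1^m\times D$,
\begin{equation}
\|\psi\|_q^q\leq C\|\na_yu\|_q^q=o(a_i),\quad\|\na\psi\|_q^q+\|\psi\|_{p+1}^{p+1}\leq Ca_i.\label{psi}
\end{equation}
Both $\psi$ and $\na\psi$ vanish a.e. for $y\notin S_i$, while $\psi=u-\wt u$ for $y\in S_i\cap B_2^k$.

Since $B_Q\not\subset S_i$, the average of $Z_i^{1/q}$ over $B_Q$ is at most $K_i^{1/q}$. By Jensen's inequality, that of $Z_i^{1/(p+1)}$ is at most $K_i^{1/(p+1)}$. Minkowski's inequality then gives
$$
\|\na_xu_Q\|_{L^q(B_1^m)}^q+\|u_Q\|_{L^{p+1}(B_1^m)}^{p+1}\leq Ca_iK_i.
$$
If $(Q')^*$ meets $Q^*$, the $L^1$ Poincar\'e inequality on $B_Q$ gives
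$$
\|u_{Q'}-u_Q\|_{L^q(B_1^m)}\leq\f{C\ell(Q)}{|B_Q|}\int_{B_Q}\|\na_yu(\cdot,y)\|_{L^q(B_1^m)}\ud y\leq C\ell(Q)(a_iK_i)^{1/q}.
$$
For $y\in Q\cap B_2^k$, we have $\na_y\wt u=\sum_{Q'}(u_{Q'}-u_Q)\na\phi_{Q'}$. Combining these estimates with \eqref{pigeon}, we obtain
\begin{equation}
\int_{B_1^m\times(S_i\cap B_2^k)}\big(|\na\wt u|^q+|\wt u|^{p+1}\big)\leq Ca_iK_i|S_i|\leq Ca_iL^{-1}.\label{utilde}
\end{equation}

\smallskip
\emph{Step 3. Equipartition on the exceptional set.} Fix $\zeta\in C_0^\infty(B_2^k)$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $B_1^k$. We test \eqref{Weak} with $\chi(x)\zeta(y)\psi$. By \eqref{flat2} and \eqref{psi}, the terms containing $\na(\chi\zeta)$, $F_i$, or $g_i$ are $o(a_i)$. Hence
$$
\int_{B_1^m\times S_i}\chi\zeta\Big(|\na u_i|^{q-2}\na u_i\cdot\na(u_i-\wt u)-|u_i|^{p-1}u_i(u_i-\wt u)\Big)=o(a_i).
$$
We estimate the terms containing $\wt u$ by H\"older's inequality and \eqref{utilde}. In the others, replacing $\chi$ by $1$ costs at most $a_i\|\tau_i\|_{L^1}$. Consequently,
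\begin{equation}
\limsup_{i\to+\infty}\left|\int_{S_i}\zeta(G_i-P_i)\right|\leq CL^{-\f1{p+1}}.\label{partition}
\end{equation}

\smallskip
\emph{Step 4. Conclusion.} Outside $S_i$, we have $|E_i|\leq4^L$. By Lemma \ref{Econst} and bounded convergence, $\int_{D\setminus S_i}\zeta(E_i-\f1m)\to0$. By \eqref{slices}, the integral over all of $D$ also tends to zero. Subtracting, we get
$$
\int_{S_i}\zeta E_i=\f1m\int_{S_i}\zeta+o(1)\leq CL^{-1}+o(1).
$$
Together with \eqref{Ei} and \eqref{partition}, this bounds $\int_{S_i}\zeta P_i$, and then $\int_{S_i}\zeta G_i$. We arrive at
$$
\limsup_{i\to+\infty}\int_{B_1^k\cap\{Z_i>4^L\}}Z_i\leq CL^{-\f1{p+1}}.
$$
Since $L$ is arbitrarily large, the lemma follows.
\end{proof}

\subsection{Bubbles on good slices} We discard a null set of $y\in D$ so that the following holds for all remaining $y$ and all $i$. The function $u_i(\cdot,y)$ belongs to $X(B_1^m)$ and has gradient $\na_xu_i(\cdot,y)$, and $y$ is a Lebesgue point of $Z_i$, of $\tau_i$, and of the map $y\mapsto u_i(\cdot,y)\in L^q(B_1^m)$. For $v=\chi u_i(\cdot,y)$, the definition of $\tau_i$ and H\"older's inequality give
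\begin{equation}
\begin{gathered}
\|\na v\|_{L^q(\R^m)}\leq(a_iG_i(y))^{\f1q}+C(a_i\tau_i(y))^{\f1{p+1}},\\
\left|\int_{\R^m}|v|^{p+1}-a_iP_i(y)\right|\leq a_i\tau_i(y).
\end{gathered}\label{cut}
\end{equation}

\begin{lem}\label{good}
Assume that $a>0$, and that along a subsequence, $y_i\in B_1^k$ satisfy
\begin{equation}
\sup_iMZ_i(y_i)<+\infty,\quad M\tau_i(y_i)\to0.\label{goodslice}
\end{equation}
Along a further subsequence, there are $J\geq0$ bubbles $W_1,\dots,W_J$, which are blow-up limits as in Proposition \ref{flat}, such that
$$
\lim_{i\to+\infty}a_iP_i(y_i)=\sum_{j=1}^J\cE(W_j)\leq\liminf_{i\to+\infty}a_iG_i(y_i).
$$
\end{lem}

\begin{proof}
By \eqref{cut} and \eqref{goodslice}, $v_i:=\chi u_i(\cdot,y_i)$ is bounded in $\dot W^{1,q}(\R^m)$. We apply Lemma \ref{profile}. It suffices to show that every profile is a bubble and a blow-up limit. Indeed, the number of profiles is then finite, because $\cE\geq\Lambda$, and the conclusion follows from \eqref{cut}.

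Let $W\neq0$ be the weak limit of $\lda_i^\beta v_i(x_i+\lda_i\cdot)$. Outside the ball with center $-x_i/\lda_i$ and radius $\delta_i/\lda_i$, the $L^{p+1}$ norm of this function is at most $(a_i\tau_i(y_i))^{1/(p+1)}\to0$. If, along a subsequence, the radii of these balls tended to zero, or their distances from the origin tended to infinity, then $W$ would vanish. Hence $\lda_i+|x_i|\leq C\delta_i\to0$.

Let $U_i=u_i^{(x_i,y_i),\lda_i}$, with rescaled data $(\wt F_i,\wt g_i)$, and fix $\rho\geq1$. For $i$ large and any $0<r\leq\rho$, a change of variables gives
\begin{align}
\f1{|B_r^k|}\int_{B_\rho^m\times B_r^k}\big(|\na U_i|^q+|U_i|^{p+1}\big)&\leq a_iMZ_i(y_i),\label{blow1}\\
\f1{|B_r^k|}\int_{B_\rho^m\times B_r^k}\big(|\na_yU_i|^q+|\wt F_i|^{q'}+|\wt g_i|^s\big)&\leq a_iM\tau_i(y_i).\label{blow2}
\end{align}
By \eqref{blow1}, a subsequence of $\{U_i\}$ converges weakly in $X$ on bounded sets. By \eqref{blow2} and Lemma \ref{defect}, the limit $U$ is independent of $y$ and is a weak solution of \eqref{LE} in $\R^n$.

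It remains to show that $U=W$. Let $U_{i,r}(x)$ be the average of $U_i(x,\cdot)$ over $B_r^k$. For $0<r\leq1$, Poincar\'e's inequality and \eqref{blow2} give
$$
\|U_{i,r}-U_{i,r/2}\|_{L^q(B_\rho^m)}\leq Cr(a_iM\tau_i(y_i))^{1/q}.
$$
We sum over $r=2^{-j}$, $j\geq0$. Since $y_i$ is a Lebesgue point, it follows that $\|U_{i,1}-U_i(\cdot,0)\|_{L^q(B_\rho^m)}\to0$. Now $U_{i,1}\wc U$. For $i$ large, $U_i(\cdot,0)$ coincides on $B_\rho^m$ with $\lda_i^\beta v_i(x_i+\lda_i\cdot)$, which converges weakly to $W$. Thus $U=W$, and $W$ is a bubble.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flat}]
By \eqref{cut} and the Sobolev inequality in $\R^m$,
$$
P_i\leq C\tau_i+Ca_i^{\f{p+1}q-1}G_i^{\f{p+1}q}\quad\text{a.e. in }D.
$$
If $a=0$, then \eqref{slices} shows that $P_i\to0$ in measure. By Lemma \ref{equi}, $P_i\to0$ in $L^1(B_1^k)$, which contradicts \eqref{slices}. Hence $a>0$.

By \eqref{slices} and the weak $(1,1)$ maximal inequality, any sequence of subsets of $B_1^k$ whose measures are bounded away from zero contains points $y_i$ satisfying \eqref{goodslice}. Suppose that the sets $\{P_i-G_i>\va\}\cap B_1^k$ had this property for some $\va>0$, along a subsequence. The corresponding points $y_i$ would contradict Lemma \ref{good}. Therefore $(P_i-G_i)_+\to0$ in measure on $B_1^k$, and also in $L^1(B_1^k)$ by Lemma \ref{equi}. Since $(G_i-P_i)\ud y\wc^*0$, it follows that $G_i-P_i\to0$ in $L^1_{\mathrm{loc}}(B_1^k)$.

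Now \eqref{Ei} and Lemma \ref{Econst} imply that $P_i\to1$ in measure on $B_1^k$. We choose $y_i$ satisfying \eqref{goodslice} and $P_i(y_i)\to1$. Lemma \ref{good} then gives $a=\sum_{j=1}^J\cE(W_j)$.
\end{proof}

\subsection{Consequences for defect measures} From now on, $m$ need not be an integer. Lemma \ref{rect} applies to the defect pair of an admissible sequence by Lemma \ref{defect} and the bound on $\sigma_i$. It applies to that of a vanishing sequence by Lemma \ref{vanish}.

\begin{cor}\label{density}
We have the following.
\begin{enumerate}[label=$(\arabic*)$]
\item Let $(\nu,A)$ be the defect pair of an admissible sequence, let $m\in\Z$, and let $\Theta,\Sigma$ be given by Lemma \ref{rect}. Then \eqref{identity} holds for $\HH^k$-a.e. $z\in\Sigma$, with bubbles as in Theorem \ref{main}.
\item If $(\nu,A)$ is the defect pair of a vanishing sequence, then $\nu(\Sigma^*(\nu))=0$.
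\end{enumerate}
\end{cor}

\begin{proof}
By Lemma \ref{rect}, we may assume that $m\in\Z$. In the first case, set $a_i=1$. In both cases, we may assume that $a_i^{-1}\sigma_i\wc^*\sigma_\infty$. The limit of $a_i^{-1}\omega_i$ is absolutely continuous. The limits of $a_i^{-1}R(\na u_i)$ and $a_i^{-1}|u_i|^{p+1}$ differ from $A\nu$ and $\nu$ by $L^1$ functions. At $\HH^k$-a.e. $z\in\Sigma$, these absolutely continuous parts have mass $o(r^k)$ in $B_r(z)$, we have $\sigma_\infty(B_r(z))=O(r^k)$, and the conclusions of Lemma \ref{rect} hold.

Fix such a point, and rotate so that $T_z\Sigma=V$. Take $r_l\to0^+$, and set $\wt u_l=u_{i_l}^{z,r_l}$ and $\wt a_l=\Theta(z)a_{i_l}$. If $i_l\to+\infty$ fast enough, then \eqref{scale} and \eqref{tangent} show that \eqref{flat1} holds for $(\wt u_l,\wt a_l)$. Since $A(z)$ vanishes on $V$, we also get
$$
\int_\cC|\na\wt u_l|^{q-2}|\na_y\wt u_l|^2+(\omega_{\wt u_l}+\sigma_{\wt u_l})(\cC)=o(\wt a_l),\quad\int_\cC|\na\wt u_l|^q=O(\wt a_l).
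$$
This implies \eqref{flat2}, directly if $q\geq2$ and by H\"older's inequality if $q<2$. We apply Proposition \ref{flat}. In the first case, $\wt a_l=\Theta(z)$, and we obtain \eqref{identity}. In the second case, $\wt a_l\to0$, which is impossible, so $\HH^k(\Sigma)=0$.
\end{proof}

\section{Clearing-out lemmas}\label{Clearing}

In this section, we show that $|u|^{p+1}$ cannot concentrate if the energy is small at a single scale.

\begin{prop}[Clearing-out]\label{clear}
For any $\eta>0$, there exists $\va>0$, depending only on $\eta,n,p$, and $q$, with the following property. If $u$ is an approximate solution in $5Q_0$, $0<a\leq\va$, and
$$
\mu_u(5Q_0)\leq a,\quad(\omega_u+\sigma_u)(5Q_0)\leq\va a,
$$
then
$$
\int_{Q_0\cap\{|u|>2a^{1/(p+1)}\}}|u|^{p+1}\leq\eta a.
$$
\end{prop}

The proof is an iteration of the following lemma. For $N\in\Z_+$, the children of a half-open cube are the $N^n$ congruent half-open cubes into which it is divided.

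\begin{lem}\label{onestep}
There exist an integer $N\geq4$ and $\delta_0>0$, depending only on $n,p$, and $q$, with the following property. If $u$ is an approximate solution in $3Q_0$, $\mu_u(3Q_0)\leq a\leq\delta_0$, and $(\omega_u+\sigma_u)(3Q_0)\leq\delta_0a$, then
$$
\sum_{Q\text{ child of }Q_0}N^k\mu_u(5Q)^2\leq\f{a^2}2.
$$
\end{lem}

\begin{proof}[Proof of Proposition \ref{clear} given Lemma \ref{onestep}]
We drop the subscript $u$. Let $\delta\in(0,\delta_0]$ be chosen later.

\smallskip
\emph{Step 1. Points with large errors.} Let $\cB$ be the set of $z\in Q_0$ for which some open cube $\wt Q$, centered at $z$ and with side at most $4$, satisfies $(\omega+\sigma)(\wt Q)>\delta\mu(\wt Q)$. The Besicovitch covering theorem gives
\begin{equation}
\mu(\cB)\leq C\delta^{-1}\va a.\label{bad1}
\end{equation}

\smallskip
\emph{Step 2. Points with large density.} For a descendant $Q$ of $Q_0$, including $Q_0$ itself, set $\theta(Q)=\ell(Q)^{-k}\mu(5Q)$. We call $Q$ good if $\theta(Q)\leq\delta$ and $Q\not\subset\cB$. If $z\in Q$, then the open cube centered at $z$ with side $4\ell(Q)$ contains $3Q$ and is contained in $5Q$. Thus a good cube satisfies $(\omega+\sigma)(3Q)\leq\delta\mu(5Q)$. By \eqref{scale} and $\ell(Q)\leq1$, we can rescale $Q$ to $Q_0$ and apply Lemma \ref{onestep} with $\theta(Q)$ in place of $a$. For any good $Q$, this gives
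$$
\sum_{Q'\text{ child of }Q}\theta(Q')\mu(5Q')\leq\f12\theta(Q)\mu(5Q).
$$
Let $\cT_0=\{Q_0\}$, and let $\cT_{j+1}$ consist of the children of the good cubes in $\cT_j$. Summing over the generations, we obtain
$$
\sum_{j\geq0}\sum_{Q\in\cT_j}\theta(Q)\mu(5Q)\leq2a^2.
$$
Let $\cB'$ be the union of the cubes in $\bigcup_j\cT_j$ with $\theta(Q)>\delta$. Then
\begin{equation}
\mu(\cB')\leq2\delta^{-1}a^2\leq2\delta^{-1}\va a.\label{bad2}
\end{equation}

\smallskip
\emph{Step 3. The remaining points.} Here we use Hedberg's argument \cite{Hed72}. Let $z\in Q_0\setminus(\cB\cup\cB')$ be a Lebesgue point of $u$, and let $Q_j$ be the descendant of side $N^{-j}$ that contains $z$. By induction, $Q_j$ belongs to $\cT_j$ and is good. Hence the average of $|\na u|$ over $Q_j$ is at most $\delta^{1/q}N^{jm/q}$. It is also at most $Cf(z)$, where $f=M(|\na u|)$. Let $\ol u$ be the average of $u$ over $Q_0$. Poincar\'e's inequality on the cubes $Q_j$ gives
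$$
|u(z)-\ol u|\leq C\sum_{j\geq0}\min\big\{N^{-j}f(z),\delta^{1/q}N^{j\beta}\big\}\leq C\delta^{\f1m}f(z)^{\f q{p+1}}.
$$
For the last inequality, we split the sum where $N^{jm/q}=\delta^{-1/q}f(z)$, and use $1-\f qm=\f q{p+1}$. Since $|\ol u|\leq a^{1/(p+1)}$, we have $|u|\leq2|u-\ol u|$ wherever $|u|>2a^{1/(p+1)}$. Moreover, $\|f\|_q^q\leq Ca$. Combining these facts with \eqref{bad1} and \eqref{bad2}, we obtain
$$
\int_{Q_0\cap\{|u|>2a^{1/(p+1)}\}}|u|^{p+1}\leq C\big(\delta^{\f{p+1}m}+\delta^{-1}\va\big)a.
$$
It remains to choose first $\delta$ and then $\va$ sufficiently small.
\end{proof}

\subsection{Proof of Lemma \ref{onestep}} For a measure $\mu$ on $3Q_0$ and $0<\rho\leq\f14$, define
$$
\cW_\rho(\mu):=\int_{\ol{2Q_0}}\rho^{-k}\mu(\ol B_\rho(z))\ud\mu(z).
$$
Up to the factor $\rho^{-k}$, this is the $\mu\times\mu$ measure of a compact subset of $3Q_0\times3Q_0$. Hence $\cW_\rho$ is upper semicontinuous under weak$^*$ convergence.

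Let $\cK$ be the set of all weak$^*$ limits of $a_i^{-1}\mu_i$, where $\{(u_i,a_i)\}$ ranges over the vanishing sequences. Its elements have mass at most $1$. By a diagonal argument, $\cK$ is sequentially compact. We claim that
\begin{equation}
\lim_{\rho\to0^+}\sup_{\mu\in\cK}\cW_\rho(\mu)=0.\label{uniform}
\end{equation}
By Lemma \ref{vanish}, any $\mu\in\cK$ has the form $h\ud z+2\nu$ with $0\leq h\leq C_0$ in $\f52Q_0$. The monotonicity of $\nu$ gives, for $z\in\ol{2Q_0}$ and $0<\rho\leq r\leq\f14$,
\begin{equation}
\rho^{-k}\mu(\ol B_\rho(z))\leq r^{-k}\mu(\ol B_r(z))+C\rho^m.\label{almost}
\end{equation}
The set $\Sigma^*(\nu)$ is Lebesgue null, and it is $\nu$-null by Corollary \ref{density}. Thus the left hand side of \eqref{almost} tends to zero as $\rho\to0^+$ for $\mu$-a.e. $z\in\ol{2Q_0}$. By dominated convergence, $\cW_\rho(\mu)\to0$ for each $\mu\in\cK$.

If \eqref{uniform} fails, there are $\gamma>0$, $\rho_j\to0^+$, and $\mu^j\in\cK$ with $\cW_{\rho_j}(\mu^j)\geq\gamma$. We may assume that $\mu^j\wc^*\mu\in\cK$. For fixed $r$ and large $j$, \eqref{almost} gives $\cW_r(\mu^j)\geq\gamma-C\rho_j^m$. By upper semicontinuity, $\cW_r(\mu)\geq\gamma$ for all $r$, a contradiction. This proves \eqref{uniform}.

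Now let $N\geq20\sqrt n$ and $\rho=5\sqrt n/N$. For the children $Q$ of $Q_0$, the cubes $5Q$ lie in $2Q_0$, have diameter $\rho$, and cover each point at most $5^n$ times. Therefore, for any measure $\mu$,
$$
\sum_{Q\text{ child of }Q_0}N^k\mu(5Q)^2\leq C_1\cW_\rho(\mu),\quad C_1=5^n(5\sqrt n)^k.
$$
By \eqref{uniform}, we can fix $N$ so that $C_1\cW_\rho\leq\f14$ on $\cK$. Suppose that the lemma fails for this $N$ and each $\delta_0=i^{-1}$. The counterexamples have $a_i>0$ and form a vanishing sequence with $C_1\cW_\rho(a_i^{-1}\mu_i)>\f12$. A subsequential limit $\mu\in\cK$ then satisfies $C_1\cW_\rho(\mu)\geq\f12$, which is impossible.\qed

\section{Proof of main theorems}\label{Proofs}

\subsection{Proof of Theorem \ref{main}} Pass to a subsequence as in Lemma \ref{defect}, with $u_i\to u$ a.e. and $\sigma_i\wc^*\sigma_\infty$. Then $\mu_i\wc^*\mu_\infty:=\mu_u+2\nu$. We claim that
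\begin{equation}
\nu(\om\setminus\Sigma^*(\nu))=0.\label{lower}
\end{equation}
Assume this for the moment. If $m\notin\Z$, then $\nu=0$ by Lemma \ref{rect}, and the strong convergence follows from the uniform convexity of $L^q$ and $L^{p+1}$. If $m\in\Z$, the second assertion follows from Lemmas \ref{defect} and \ref{rect} and Corollary \ref{density}. If $u_i\geq0$, then the bubbles are nonnegative, so each has energy $\Lambda$.

Let us prove \eqref{lower}. For $z_0\in\om$, let $Q(r)$ be the open cube with center $z_0$ and side $r$, and set $h(r)=\nu(\ol{Q(r)})$. By differentiation with respect to $\nu$, for $\nu$-a.e. $z_0$ there is $L<+\infty$ such that
\begin{equation}
r^n+(\mu_\infty+\sigma_\infty)(\ol{Q(r)})\leq Lh(r)\quad\text{for all small }r.\label{diff}
\end{equation}
For $\nu$-a.e. $z_0$, there are also constants $F_0\in\R^n$ and $g_0\in\R$ such that
$$
\int_{Q(r)}\big(|F-F_0|^{q'}+|g-g_0|^s\big)=o(h(r)).
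$$
Indeed, we take the Lebesgue values on the absolutely continuous part of $\nu$, and zero on its singular part. Fix a point with both properties. The equation \eqref{Weak} is unchanged if the data of $u_i$ are replaced by
$$
\Big(F_i-F_0-\f{g_0}n(z-z_0),\ g_i-g_0\Big).
$$
With these data, \eqref{diff} gives
\begin{equation}
\limsup_{i\to+\infty}(\omega_i+r\sigma_i)(Q(r))=o(h(r))\quad\text{as }r\to0^+.\label{errors}
\end{equation}

Let $\eta=(2L)^{-1}6^{-n-1}$, let $\va$ be given by Proposition \ref{clear}, and set $a(r)=2L(r/5)^{-k}h(r)$. Suppose that $z_0\notin\Sigma^*(\nu)$. Then $0<a(r)\leq\va$ for all small $r$. By \eqref{scale}, \eqref{diff}, and \eqref{errors}, for any small $r$ and all sufficiently large $i$, Proposition \ref{clear} applies to $u_i^{z_0,r/5}$ with $a=a(r)$. Scaling back, we find $b>0$, independent of $i$, such that
$$
\int_{Q(r/5)}|u_i|^{p+1}\leq\int_{Q(r/5)}\min\{|u_i|,b\}^{p+1}+2L\eta h(r).
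$$
We let $i\to+\infty$, using lower semicontinuity on the left and bounded convergence on the right. This gives $\nu(Q(r/5))\leq2L\eta h(r)$, and so $h(r/6)\leq6^{-n-1}h(r)$ for all small $r$. By iteration, $h(r)=O(r^{n+1})$, which contradicts \eqref{diff}. Hence $z_0\in\Sigma^*(\nu)$, and \eqref{lower} holds.\qed

\subsection{Proof of Theorem \ref{flow}} We reduce the problem to time slices, as Ilmanen \cite{Ilm93} did for the Allen--Cahn equation.

\subsubsection*{Step 1. Convergence of the energy at almost every time} The sequence is bounded in $H^1(\om\times(0,1))$. Passing to a subsequence, we may assume that $u_i\to u$ in $L^2_{\mathrm{loc}}$ and a.e., and that $u_i(\cdot,t)\to u(\cdot,t)$ in $L^2_{\mathrm{loc}}(\om)$ for a.e. $t$. The limit solves \eqref{Fuj} weakly. Testing with $\vp u_i$ and $\vp u$, as in Lemma \ref{defect}, we see that $|\na u_i|^2$ and $|u_i|^{p+1}$ have the same space-time defect measure $\nu$. Hence
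\begin{equation}
e(u_i)\ud z\ud t\wc^*e(u)\ud z\ud t+\f1m\nu.\label{est}
\end{equation}

Let $\mathcal D$ be a countable family of nonnegative functions in $C_0^\infty(\om)$, chosen so that each nonnegative continuous function with compact support in $\om$ is a uniform limit of members of $\mathcal D$ supported in a common compact set. For $\vp\in\mathcal D$, set $h_i^\vp(t)=\int e(u_i(\cdot,t))\vp$. By \eqref{LEI},
$$
(h_i^\vp)'\leq\int_\om|\pa_tu_i||\na u_i||\na\vp|
$$
in the sense of distributions. Both $h_i^\vp$ and the right hand side are bounded in $L^1(0,1)$, so $h_i^\vp$ is bounded in $BV_{\mathrm{loc}}(0,1)$. Along a further subsequence, $h_i^\vp\to h^\vp$ in $L^1_{\mathrm{loc}}(0,1)$ and a.e., for all $\vp\in\mathcal D$.

\subsubsection*{Step 2. Quantization} For a.e. $t$, the identities \eqref{Fuj} and \eqref{ParSta} hold on the time slice for all $i$. Thus $u_i(\cdot,t)$ is an approximate solution with $\sigma_i=|\pa_tu_i||\na u_i|\ud z$. As its data, we take $g_i=0$ and the gradient $F_i$ of the Newtonian potential of $\pa_tu_i(\cdot,t)$, normalized so that $\dv F_i=\pa_tu_i(\cdot,t)$. By Fatou's lemma, for a.e. $t$ there is a subsequence, depending on $t$, along which
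$$
\int_{\om\times\{t\}}\big(|\na u_i|^2+|u_i|^{p+1}+|\pa_tu_i|^2\big)
$$
is bounded. Along it, $\{F_i\}$ is precompact in $L^2(\om)$, so a further subsequence is admissible. Its weak limit is $u(\cdot,t)$. Let $\nu_t$ be the defect measure given by Theorem \ref{main}. Then
$$
h^\vp(t)=\int e(u(\cdot,t))\vp+\f1m\int\vp\ud\nu_t\quad\text{for any }\vp\in\mathcal D.
$$
This shows that $\nu_t$ does not depend on the last choices of subsequences, and that it is measurable in $t$. Integrating against test functions of $t$ and comparing with \eqref{est}, we obtain $\nu=\nu_t\ud t$. The first two assertions now follow from Theorem \ref{main}.

\subsubsection*{Step 3. Brakke's inequality} By parabolic regularity, $u$ is a classical solution in $U$. In particular, it satisfies \eqref{ParSta} there, as well as \eqref{LEI} with equality. Let $d_i=u_i-u$. Along a subsequence, as measures on $U$,
$$
\na d_i\otimes\na d_i\wc^*A\nu,\quad\pa_td_i\na d_i\wc^*\xi,\quad|\pa_td_i|^2\wc^*\gamma,
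$$
where $A\geq0$ has trace one. By weak convergence, these are also the defects of the corresponding quadratic expressions in $u_i$. The Cauchy--Schwarz inequality gives $|\int Y\cdot\mathrm d\xi|\leq C\|Y\|_{L^2(\nu)}$ for $Y\in C_0^\infty(U,\R^n)$. Hence $\xi=-\f1m\bH\nu$ for some $\bH\in L^2(\nu)$.

We pass to the limit in \eqref{ParSta} and subtract the same identity for $u$. For a.e. $t$, this gives $\dv((I-mA)\nu_t)=\bH\nu_t$. By Lemma \ref{rect}, $I-mA$ is the projection onto the tangent space of $\Sigma_t$. Thus $\bH(\cdot,t)$ is the generalized mean curvature, and $A\leq\f1mI$. For $\vp\geq0$ and $Y\in C_0^\infty(U,\R^n)$, we have
$$
0\leq\lim_{i\to+\infty}\iint\vp|\pa_td_i+Y\cdot\na d_i|^2\leq\int\vp\ud\gamma+\f1m\int\vp\big(|Y|^2-2Y\cdot\bH\big)\ud\nu.
$$
Letting $Y\to\bH$ in $L^2(\nu)$, we obtain $\gamma\geq\f1m|\bH|^2\nu$. Finally, we pass to the limit in \eqref{LEI} and subtract the equality for $u$ to get
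$$
\f1m\int(\pa_t\vp+\na\vp\cdot\bH)\ud\nu\geq\int\vp\ud\gamma.
$$
These two inequalities imply \eqref{Brakke}.\qed

\subsection{Proof of Theorem \ref{partial}} Let $C_0$ be the constant in Lemma \ref{vanish}, and fix $\kappa\in(0,\f15)$ with $C_0(5\kappa)^n<\kappa^{n-q/2}$. We claim that there is $\va_1>0$ such that any stationary solution in $5Q_0$ with $\mu_u(5Q_0)\leq\va_1$ satisfies
\begin{equation}
\mu_u(5\kappa Q_0)\leq\kappa^{n-\f q2}\mu_u(5Q_0).\label{decay}
\end{equation}
Otherwise, there are stationary solutions $u_i$ violating \eqref{decay} with $0<a_i:=\mu_i(5Q_0)\to0$. They form a vanishing sequence, and we apply Lemma \ref{vanish}. For $w_i=a_i^{-1/(p+1)}u_i$, Proposition \ref{clear} gives $\int_{Q_0\cap\{|w_i|>2\}}|w_i|^{p+1}\to0$. Since $w_i\to c$ a.e., the defect measure $\nu$ vanishes in the interior of $Q_0$. Hence $\limsup_ia_i^{-1}\mu_i(5\kappa Q_0)\leq C_0(5\kappa)^n$, which contradicts the choice of $\kappa$.

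Since $n-\f q2>k$, the smallness assumption is inherited by $u^{0,\kappa}$, and so \eqref{decay} can be iterated. If $\va_0$ is small, we can start the iteration from the cube of side $r/\sqrt n$ centered at any $z'\in B_{r/2}(z)$. We obtain
$$
\int_{B_\rho(z')}|\na u|^q\leq C(r)\rho^{n-\f q2}\quad\text{for }z'\in B_{r/2}(z)\text{ and }0<\rho<\f r2.
$$
By Morrey's lemma, $u$ is locally H\"older continuous in $B_{r/2}(z)$. The right hand side of \eqref{LE} is then locally bounded, and the $C^{1,\alpha}$ regularity follows from \cite{DiB83,Tol84}. Consequently, the points near which $u$ is not $C^{1,\alpha}$ form a relatively closed subset of $\Sigma^*(\mu_u)$. Since $\mu_u$ is absolutely continuous, $\HH^k(\Sigma^*(\mu_u))=0$.\qed

\begin{thebibliography}{ADHR19}

\bibitem[AF84]{AF84} E. Acerbi and N. Fusco, Semicontinuity problems in the calculus of variations, \emph{Archive for Rational Mechanics and Analysis}, \textbf{86} (1984), 125--145.

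\bibitem[All72]{All72} W. K. Allard, On the first variation of a varifold, \emph{Annals of Mathematics}, \textbf{95} (1972), 417--491.

\bibitem[All86]{All86} W. K. Allard, An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled, \emph{Proceedings of Symposia in Pure Mathematics}, \textbf{44} (1986), 1--28.

\bibitem[ADHR19]{ADHR19} A. Arroyo-Rabasa, G. De Philippis, J. Hirsch, and F. Rindler, Dimensional estimates and rectifiability for measures satisfying linear PDE constraints, \emph{Geometric and Functional Analysis}, \textbf{29} (2019), 639--658.

\bibitem[BM92]{BM92} L. Boccardo and F. Murat, Almost everywhere convergence of the gradients of solutions to elliptic and parabolic equations, \emph{Nonlinear Analysis}, \textbf{19} (1992), 581--597.

\bibitem[Bra78]{Bra78} K. A. Brakke, The motion of a surface by its mean curvature, Princeton University Press, 1978.

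\bibitem[CGS89]{CGS89} L. Caffarelli, B. Gidas, and J. Spruck, Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth, \emph{Communications on Pure and Applied Mathematics}, \textbf{42} (1989), 271--297.

\bibitem[CFR20]{CFR20} G. Ciraolo, A. Figalli, and A. Roncoroni, Symmetry results for critical anisotropic $p$-Laplacian equations in convex cones, \emph{Geometric and Functional Analysis}, \textbf{30} (2020), 770--803.

\bibitem[DMP10]{DMP10} M. del Pino, M. Musso, and F. Pacard, Bubbling along boundary geodesics near the second critical exponent, \emph{Journal of the European Mathematical Society}, \textbf{12} (2010), 1553--1605.

\bibitem[DiB83]{DiB83} E. DiBenedetto, $C^{1+\alpha}$ local regularity of weak solutions of degenerate elliptic equations, \emph{Nonlinear Analysis}, \textbf{7} (1983), 827--850.

\bibitem[FMP98]{FMP98} I. Fonseca, S. M\"uller, and P. Pedregal, Analysis of concentration and oscillation effects generated by gradients, \emph{SIAM Journal on Mathematical Analysis}, \textbf{29} (1998), 736--756.

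\bibitem[FWZ24]{FWZ24} H. Fu, W. Wang, and Z. Zhang, Quantitative stratification and sharp regularity estimates for supercritical semilinear elliptic equations, \emph{arXiv:2408.06726}, (2024).

\bibitem[Ger98]{Ger98} P. G\'erard, Description du d\'efaut de compacit\'e de l'injection de Sobolev, \emph{ESAIM: Control, Optimisation and Calculus of Variations}, \textbf{3} (1998), 213--233.

\bibitem[Hed72]{Hed72} L. I. Hedberg, On certain convolution inequalities, \emph{Proceedings of the American Mathematical Society}, \textbf{36} (1972), 505--510.

\bibitem[Ilm93]{Ilm93} T. Ilmanen, Convergence of the Allen--Cahn equation to Brakke's motion by mean curvature, \emph{Journal of Differential Geometry}, \textbf{38} (1993), 417--461.

\bibitem[JNRT20]{JNRT20} B. Jaye, F. Nazarov, M. C. Reguera, and X. Tolsa, The Riesz transform of codimension smaller than one and the Wolff energy, \emph{Memoirs of the American Mathematical Society}, \textbf{266} (2020).

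\bibitem[KT14]{KT14} K. Kasai and Y. Tonegawa, A general regularity theory for weak mean curvature flow, \emph{Calculus of Variations and Partial Differential Equations}, \textbf{50} (2014), 1--68.

\bibitem[Lin99]{Lin99} F. Lin, Gradient estimates and blow-up analysis for stationary harmonic maps, \emph{Annals of Mathematics}, \textbf{149} (1999), 785--829.

\bibitem[LR02]{LR02} F. Lin and T. Rivi\`ere, Energy quantization for harmonic maps, \emph{Duke Mathematical Journal}, \textbf{111} (2002), 177--193.

\bibitem[Mat95]{Mat95} P. Mattila, Geometry of sets and measures in Euclidean spaces, Cambridge University Press, 1995.

\bibitem[MW10]{MW10} C. Mercuri and M. Willem, A global compactness result for the $p$-Laplacian involving critical nonlinearities, \emph{Discrete and Continuous Dynamical Systems}, \textbf{28} (2010), 469--493.

\bibitem[Mos03]{Mos03} R. Moser, Stationary measures and rectifiability, \emph{Calculus of Variations and Partial Differential Equations}, \textbf{17} (2003), 357--368.

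\bibitem[NV19]{NV19} A. Naber and D. Valtorta, Energy identity for stationary Yang Mills, \emph{Inventiones mathematicae}, \textbf{216} (2019), 847--925.

\bibitem[NV24]{NV24} A. Naber and D. Valtorta, Energy identity for stationary harmonic maps, \emph{arXiv:2401.02242}, (2024).

\bibitem[Oku21]{Oku21} M. Okumura, Profile decomposition in Sobolev spaces and decomposition of integral functionals II: homogeneous case, \emph{arXiv:2109.08177}, (2021).

\bibitem[Ope26]{Ope26} OpenAI, A codimension-one bound for the singular set of a stationary integral varifold, preprint, \texttt{github.com/openai/math}, (2026).

\bibitem[Pac93]{Pac93} F. Pacard, Partial regularity for weak solutions of a nonlinear elliptic equation, \emph{Manuscripta Mathematica}, \textbf{79} (1993), 161--172.

\bibitem[Pac94]{Pac94} F. Pacard, Convergence and partial regularity for weak solutions of some nonlinear elliptic equation: the supercritical case, \emph{Annales de l'Institut Henri Poincar\'e C}, \textbf{11} (1994), 537--551.

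\bibitem[PP15]{PP15} G. Palatucci and A. Pisante, A global compactness type result for Palais--Smale sequences in fractional Sobolev spaces, \emph{Nonlinear Analysis}, \textbf{117} (2015), 1--7.

\bibitem[PS23]{PS23} A. Pigati and D. Stern, Quantization and non-quantization of energy for higher-dimensional Ginzburg--Landau vortices, \emph{Ars Inveniendi Analytica}, (2023), arXiv:2204.06491.

\bibitem[Sci16]{Sci16} B. Sciunzi, Classification of positive $\mathcal D^{1,p}(\R^N)$-solutions to the critical $p$-Laplace equation in $\R^N$, \emph{Advances in Mathematics}, \textbf{291} (2016), 12--23.

\bibitem[Sol95]{Sol95} S. Solimini, A note on compactness-type properties with respect to Lorentz norms of bounded subsets of a Sobolev space, \emph{Annales de l'Institut Henri Poincar\'e C}, \textbf{12} (1995), 319--337.

\bibitem[Ste70]{Ste70} E. M. Stein, Singular integrals and differentiability properties of functions, Princeton University Press, 1970.

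\bibitem[Str84]{Str84} M. Struwe, A global compactness result for elliptic boundary value problems involving limiting nonlinearities, \emph{Mathematische Zeitschrift}, \textbf{187} (1984), 511--517.

\bibitem[Tol84]{Tol84} P. Tolksdorf, Regularity for a more general class of quasilinear elliptic equations, \emph{Journal of Differential Equations}, \textbf{51} (1984), 126--150.

\bibitem[Vet16]{Vet16} J. V\'etois, A priori estimates and application to the symmetry of solutions for critical $p$-Laplace equations, \emph{Journal of Differential Equations}, \textbf{260} (2016), 149--161.

\bibitem[WW15]{WW15} K. Wang and J. Wei, Analysis of blow-up locus and existence of weak solutions for nonlinear supercritical problems, \emph{International Mathematics Research Notices}, \textbf{2015} (2015), 2634--2670.

\bibitem[WW21]{WW21} K. Wang and J. Wei, Refined blowup analysis and nonexistence of Type II blowups for an energy critical nonlinear heat equation, \emph{arXiv:2101.07186}, (2021).

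\end{thebibliography}
\end{document}
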